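\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\MAST}{\mathrm{MAST}}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}

\title{Common minors and topological minors of two random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how large a tree can be contained in two independent random trees
as a minor or as a topological minor. For critical Bienaym\'e trees with finite
variance and $n$ vertices, the largest common minor misses
$(c+o(1))n/\sqrt{\ln n}$ vertices, where $c$ is given by an entropy formula.
For uniform binary trees, the largest common topological minor has
$n^{\gamma+o(1)}$ vertices, where $0.8928\leq\gamma<1$, and $\gamma$ is exactly
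twice the growth exponent of the maximum agreement subtree. We also obtain the
leading order of the edit distance between two unordered random trees.
\end{abstract}

\section{Introduction}\label{intro}

A standard way to compare two trees is to look for the largest tree that they
both contain. There are three classical meanings of containment. A tree $s$ may
be a \emph{subtree} of $t$; it may be a \emph{topological minor} of $t$, which
means that some subdivision of $s$ is a subtree; or it may be a \emph{minor} of
$t$, which means that it can be obtained from $t$ by contracting edges. The
associated algorithmic problems have long been studied, see \cite{GN,MT,ZSS},
but the question of how large the answer typically is has been taken up only
recently. Angel, Atamanchuk, Brandenberger, Donderwinkel and Khanfir showed
that, under a moment assumption, the largest common subtree of two independent
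critical Bienaym\'e (Galton--Watson) trees with $n$ vertices has size of order
$\sqrt n$, and identified its scaling limit, \cite{AABDK}. For uniform
attachment trees, see \cite{UA}. To our knowledge, the corresponding problems
for the other two notions of containment have remained open. In this article we
treat both, and find that the three notions give three different orders of
magnitude.

Let $\xi$ be a random variable with distribution $(p_d)_{d\geq0}$, mean $1$ and
variance $\sigma^2\in(0,\infty)$. Write $T$ for the Bienaym\'e tree with this
offspring distribution, and $T_n$ for $T$ conditioned to have $n$ vertices;
limits are taken along those $n$ for which this is possible. If the root of a
rooted tree $t$ has $d$ children, and the subtrees rooted at these children fall
into isomorphism classes of sizes $m_1,m_2,\dots$, set
\begin{equation}\label{gdef}
g(t):=-\ln p_d-\ln\frac{d!}{m_1!\,m_2!\cdots},
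\qquad\mbox{and define}\qquad h:=\EE g(T).
\end{equation}
In Section \ref{entsec} we show that $h\in(0,\infty)$, and that it is the
entropy per vertex of the isomorphism class of $T_n$. Denote by $M(t,t')$ the
largest number of vertices of a tree that is a minor of both $t$ and $t'$. Here
$t$ and $t'$ are regarded as graphs, with no root, labels or planar order, and
we stress that the minor is required to be connected.

\begin{thm}\label{first}
If $T_n$ and $T_n'$ are independent, then, as $n\to\infty$,
\[\frac{\sqrt{\ln n}}{n}\left(n-M(T_n,T_n')\right)\rightarrow
c_*:=\sqrt{\frac{2h}{\pi\sigma^2}}\qquad\mbox{in }L^1.\]
\end{thm}

For topological minors we consider binary trees. Let $B_n$ be uniformly
distributed on the trees that have all degrees equal to $1$ or $3$ and leaves
labelled $1,\dots,n$. Denote by $\Top(t,t')$ the largest number of vertices of a
tree that is a topological minor of both $t$ and $t'$, the labels being ignored.
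This quantity turns out to be governed by a labelled one from phylogenetics. For
a set of labels $A$, let $t|A$ be the subtree of $t$ spanned by $A$, with its
vertices of degree two suppressed. The size of the \emph{maximum agreement
subtree}, $\MAST(t,t')$, is the largest $|A|$ for which $t|A$ and $t'|A$ are the
same labelled tree.

\begin{thm}\label{second}
There exists a constant $\gamma\in[0.8928,1)$ such that, if $B_n$ and $B_n'$ are
independent, then, as $n\to\infty$,\\
(a) $\ln\Top(B_n,B_n')/\ln n\to\gamma$ in probability,\\
(b) $\ln\MAST(B_n,B_n')/\ln n\to\gamma/2$ in probability.\\
The same limits hold when $\Top$ and $\MAST$ are replaced by their expectations.
\end{thm}

We now describe how these results relate to earlier work. The maximum agreement
subtree of random trees was first studied by Bryant, McKenzie and Steel, who
gave an upper bound of order $\sqrt n$, \cite{BMS}. Aldous used the recursive
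self-similarity of the continuum random tree, \cite{AldRec}, to obtain a lower
bound with exponent $(\sqrt3-1)/2$, \cite{AldLCS}. Khezeli, \cite{Khezeli},
improved this to
\begin{equation}\label{khezeli}
\EE\,\MAST(B_n,B_n')\geq cn^{0.4464}
\end{equation}
for some $c>0$, and Budzinski and S\'enizergues, \cite{BS}, proved that there is
an $\varepsilon_0>0$ for which
\begin{equation}\label{bs}
\PP\left(\MAST(B_n,B_n')\geq n^{1/2-\varepsilon_0}\right)\to0.
\end{equation}
The range given for $\gamma$ comes from these two results, which are not used
elsewhere. We do not find the value of $\gamma$; Theorem \ref{second} shows that
finding it is equivalent to finding the exponent in the labelled problem. Our
recursive construction is of the kind used in \cite{AldLCS,Khezeli}, but with an
optimal matching of many leaves at each step. The passage between labelled and
unlabelled trees uses a division into pieces with at most two boundary edges,
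similar to the one applied by Misra and Sullivant to trees of the same shape,
\cite{MS}.

The scale $n/\sqrt{\ln n}$ in Theorem \ref{first} is familiar from the problem
of counting the distinct fringe subtrees of a single random tree, which goes
back to \cite{FSS}. For unordered trees that problem was studied in \cite{SBW},
and the device of separating common from rare fringe subtrees at an entropy
threshold appears there and in \cite{Wagner}. Our common minor is built by
contracting all the vertices whose fringe subtree is rare. The main point is
then to prove that, to leading order, nothing is gained by matching subtrees
that are only approximately isomorphic.

As an example, if $p_0=p_2=1/2$, then $h=\frac12(1+\rho)\ln2$, where
$\rho=0.2710\dots$ is the probability that two independent copies of $T$ are
isomorphic, and so $c_*=0.5295\dots$. In this case $T_{2n-1}$, with its root
suppressed, has the shape of $B_n$. Thus two uniform binary trees with $n$
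leaves have a largest common subtree of order $n^{1/2}$, a largest common
topological minor of size $n^{\gamma+o(1)}$, and a largest common minor of size
$2n-(2c_*+o(1))n/\sqrt{\ln n}$.

Finally, let $d(t,t')$ be the least number of edge contractions and inverse
contractions that transform $t$ into $t'$. This is the unlabelled, unrooted form
of the unordered edit distance of \cite{ZSS}. An inverse contraction followed by
a contraction can always be either cancelled, or replaced by a contraction
followed by an inverse contraction. Hence $d(t,t')=|t|+|t'|-2M(t,t')$, where
$|t|$ is the number of vertices of $t$, and Theorem \ref{first} has the
following consequence.

\begin{cor}
If $T_n$ and $T_n'$ are independent, then
$n^{-1}\sqrt{\ln n}\;d(T_n,T_n')\to2c_*$ in $L^1$.
\end{cor}

The article is arranged as follows. Section \ref{gwsec} collects the estimates
that we need for Bienaym\'e trees, and Section \ref{entsec} identifies $h$ as an
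entropy. Theorem \ref{first} is proved in Section \ref{minorsec}. In Section
\ref{decompsec} we decompose the uniform binary tree into independent copies of
itself, and deduce the existence of $\gamma$. The comparison with agreement
subtrees, which completes the proof of Theorem \ref{second}, is made in Section
\ref{mastsec}.

\section{Conditioned Bienaym\'e trees}\label{gwsec}

We start with some notation. For a vertex $v$ of a rooted tree $t$, let $d_v$ be
its number of children, and let $t(v)$ be the \emph{fringe subtree} consisting
of $v$ and its descendants. The height of $t$ is $\hgt(t)$. Isomorphisms of
rooted trees, written $\cong$, preserve the root but need not preserve the order
of children, and a \emph{shape} is an isomorphism class. Let
$\nu(t):=\PP(T\cong t)$, which defines a probability measure on shapes. We write
$\ell:=\ln n$, and use $c$ and $C$ for positive constants that may depend on the
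offspring distribution and change from line to line.

Let $S_n:=\xi_1+\dots+\xi_n$ be a sum of independent copies of $\xi$, and
$q_n:=\PP(|T|=n)$. A plane tree is coded by the list of the numbers $d_v$ in
depth-first order, and no such code is a proper prefix of another. By the cycle
lemma, reading the code cyclically from a given vertex is a bijection between
plane trees with $n$ vertices, one of them distinguished, and sequences of $n$
non-negative integers with sum $n-1$. Together with the local limit theorem,
this gives
\begin{equation}\label{llt}
q_n=\frac{\PP(S_n=n-1)}{n}\asymp n^{-3/2},\qquad
\sup_j\PP(S_n=j)\leq C(n+1)^{-1/2},
\end{equation}
the first estimate holding whenever $q_n>0$. Moreover, as $x\to\infty$,
\begin{equation}\label{tails}
\PP(|T|>x)\sim\sqrt{\frac{2}{\pi\sigma^2x}},\qquad
\PP(\hgt(T)>x)\sim\frac{2}{\sigma^2x}.
\end{equation}
See \cite{Janson} for these classical facts, and \cite{KNS} for the last one.
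If $T$ is generated in depth-first order from $\xi_1,\xi_2,\dots$, then the
event $\{|T|\geq i\}$ is independent of $\xi_i$. Consequently, for every
function $G\geq0$ and $y\geq1$,
\begin{equation}\label{wald}
\EE\Big(\sum_{v\in T}G(d_v);\ |T|\leq y\Big)\leq
\EE G(\xi)\sum_{i\leq y}\PP(|T|\geq i)\leq C\sqrt y\,\EE G(\xi).
\end{equation}

For a set of shapes $\mathcal A$, let $N_{\mathcal A}$ be the number of vertices
$v$ of $T_n$ with $T_n(v)\in\mathcal A$, and write $N_t$ when
$\mathcal A=\{t\}$. The following lemma is a quantitative form of the law of
large numbers for fringe subtrees, \cite{AldFringe}.

\begin{lem}\label{fringe}
For all large $n$, and every set $\mathcal A$ of shapes with at most $\ell^2$
vertices,
\[\EE\left|N_{\mathcal A}-n\nu(\mathcal A)\right|\leq
\ell^5\left(1+\sqrt{n\nu(\mathcal A)}\right).\]
\end{lem}
\begin{proof}
Arrange $\xi_1,\dots,\xi_n$ in a cycle, and let $J_i$ be the indicator that the
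code of a plane tree with shape in $\mathcal A$ starts at position $i$. By the
cycle lemma and the prefix property, $N_{\mathcal A}$ has the law of
$\sum_iJ_i$ conditioned on $S_n=n-1$. Without the conditioning, $J_i$ has mean
$\nu(\mathcal A)$ and depends on $L:=\lfloor\ell^2\rfloor$ consecutive entries.
Divide the first $L\lfloor n/L\rfloor$ positions into their residue classes
modulo $L$, and put each remaining position in a class of its own. There are at
most $2L$ classes, and within each the $J_i$ are independent. By Bernstein's
inequality, the sum over a class differs from its mean by more than
$x:=\ell\sqrt{n\nu(\mathcal A)}+\ell^2$ with probability at most
$2e^{-\ell^2/4}$. Since $\PP(S_n=n-1)\geq cn^{-1/2}$, the expectation in the
lemma is at most $2Lx+CLn^{3/2}e^{-\ell^2/4}$, which gives the result.
\end{proof}

\section{Entropy of the unordered shape}\label{entsec}

Whether a shape $t$ is likely to occur in the fringe of $T_n$ depends on how
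$I(t):=-\ln\nu(t)$ compares with $\ell$. The aim of this section is therefore to
find the tail of $I(T)$. Decomposing $T$ at its root shows that $\nu(t)$ is
$e^{-g(t)}$ times the product of $\nu(t(v))$ over the children $v$ of the root,
and hence
\begin{equation}\label{additive}
I(t)=\sum_{v\in t}g(t(v)).
\end{equation}
Note that $|g(t(v))|\leq G(d_v)$, where $G(d):=-\ln p_d+\ln d!$. We have
$\EE G(\xi)<\infty$, because $-\sum_dp_d\ln p_d\leq\sum_dp_d\ln2^{d+1}$ and
$\ln d!\leq d^2$. In particular, $h$ is well defined and finite.

\begin{lem}\label{aep}
(a) $I(T_n)/n\to h$ in probability.\\
(b) The constant $h$ is strictly positive.
\end{lem}
\begin{proof}
For fixed $s$, Lemma \ref{fringe} shows that the terms of (\ref{additive}) with
$|T_n(v)|\leq s$ have a sum which, divided by $n$, converges in $L^1$ to
$\EE(g(T);|T|\leq s)$. By the cycle lemma and (\ref{llt}), a uniformly chosen
vertex of $T_n$ has $d$ children with probability
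$p_d\PP(S_{n-1}=n-1-d)/\PP(S_n=n-1)\leq Cp_d$. So, for any $K$,
\[\limsup_{n\to\infty}\frac1n\,\EE\sum_{v:\,|T_n(v)|>s}|g(T_n(v))|\leq
C\,\EE\big(G(\xi);G(\xi)>K\big)+K\,\PP(|T|>s).\]
Letting $s\to\infty$ and then $K\to\infty$ proves (a).

For (b), choose $d\geq2$ with $p_d>0$, and put $a:=3d+1$. There are two shapes
of $d$-ary tree with three internal vertices, and so
$\kappa:=\max_t\PP(T_a\cong t)<1$. Mark the vertices $v$ of $T_n$ with
$|T_n(v)|=a$, and let $\hat T$ be the marked plane tree that remains when their
descendants are deleted. Given $\hat T$, the fringe subtrees at the marks are
independent copies of $T_a$. Let $V$ be the number of marks, and $V_*$ the
number of their orbits under the automorphisms of $\hat T$, regarded as a marked
unordered rooted tree. If two ways of filling in the marks produce isomorphic
trees, then they place the same multiset of shapes on each orbit. By
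conditioning on all but one of the subtrees in an orbit, we see that any given
multiset has probability at most $\kappa$. Since $V_*$ depends only on the shape
of $T_n$, and $\nu(t)\leq\PP(T_n\cong t)$ when $|t|=n$, it follows that
\begin{equation}\label{orbits}
I(T_n)\geq V_*\ln(1/\kappa).
\end{equation}

For a vertex $u$ other than the root, let $w(u)$ be the number of children $u'$
of its parent, including $u$, for which $|T_n(u')|=|T_n(u)|$. The orbit of a mark
$v$ has at most $\prod_uw(u)$ elements, where the product is over $v$ and its
ancestors other than the root. As $V_*$ is the sum over the marks of the
reciprocals of their orbit sizes, Jensen's inequality and $\ln w\leq w-1$ yield
\[V_*\geq Ve^{-W/V},\qquad\mbox{where }W:=\sum_u|T_n(u)|\,(w(u)-1).\]
To estimate $W$, consider an ordered pair of distinct siblings whose fringe
subtrees both have $j$ vertices. Deleting these two subtrees leaves a plane tree
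with $m=n-2j$ vertices, one of which is distinguished. By the cycle lemma and
(\ref{llt}), the expected number of such pairs is
\[\frac{q_j^2}{q_n}\sum_{i\geq0}(i+2)(i+1)p_{i+2}\,\PP(S_{m-1}=m-1-i)
\leq Cj^{-3}n^{3/2}m^{-1/2}.\]
Thus $\EE W\leq Cn^{3/2}\sum_{j<n/2}j^{-2}(n-2j)^{-1/2}\leq Cn$. Since
$V/n\to q_a>0$ in probability, we have $V_*\geq cn$ with probability at least
$1/2$ for large $n$. In view of (a) and (\ref{orbits}), this forces $h>0$.
\end{proof}

We can now see where the constant of Theorem \ref{first} comes from.

\begin{propn}\label{itail}
As $x\to\infty$, we have $\PP(I(T)>x)\sim c_*x^{-1/2}$.
\end{propn}
\begin{proof}
By (\ref{wald}), (\ref{additive}) and Markov's inequality,
\begin{equation}\label{small}
\PP(I(T)>x,\ |T|\leq y)\leq C\sqrt y/x,\qquad y\geq1.
\end{equation}
Fix $\delta\in(0,1/h)$. For any $\eta>0$, Lemma \ref{aep}(a) and (\ref{tails})
give
\[\PP\big(|T|>\delta x,\ |I(T)-h|T||>\eta|T|\big)=o(x^{-1/2}).\]
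Using (\ref{tails}) again, and letting $\eta\to0$, we deduce that
\[\PP(I(T)>x,\ |T|>\delta x)\sim\PP(|T|>x/h)\sim c_*x^{-1/2}.\]
By (\ref{small}), the trees with $|T|\leq\delta x$ contribute at most
$C\sqrt\delta\,x^{-1/2}$, and $\delta$ may be taken arbitrarily small.
\end{proof}

\section{Common minors}\label{minorsec}

In this section we prove Theorem \ref{first}. Throughout, $\varepsilon\in(0,1)$
is fixed, and a prime on a count indicates that it refers to $T_n'$. We first
construct a large common minor.

\begin{propn}\label{upper}
We have $\limsup_{n\to\infty}n^{-1}\sqrt\ell\;\EE(n-M(T_n,T_n'))\leq c_*$.
\end{propn}
\begin{proof}
Let $\mathcal C$ be the set of shapes $t$ with $|t|\leq\ell^2$ and
$I(t)\leq(1-\varepsilon)\ell$, so that $|\mathcal C|\leq n^{1-\varepsilon}$.
Write $m_t(u)$ for the number of children of the root of $u$ whose fringe
subtree has shape $t$. Since $\EE\xi=1$, we have $\EE m_t(T)=\nu(t)$, and so
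$\nu(u)\leq\nu(t)$ whenever $m_t(u)\geq1$. Hence $\mathcal C$ contains all the
fringe subtrees of its members.

It follows that, for large $n$, the vertices $v$ with $T_n(v)\notin\mathcal C$
form a connected set containing the root. Contract this set to a point. In the
resulting tree the root carries $Z_t$ subtrees of shape $t$ for each
$t\in\mathcal C$, where
\[Z_t=N_t-\sum_{u\in\mathcal C}m_t(u)N_u,\qquad
\sum_{t\in\mathcal C}|t|Z_t=N_{\mathcal C}.\]
The tree whose root carries $\min(Z_t,Z_t')$ subtrees of each shape
$t\in\mathcal C$ is a minor of both $T_n$ and $T_n'$. As
$\sum_t|t|m_t(u)<|u|$, we obtain
\[n-M(T_n,T_n')\leq n-N_{\mathcal C}+\sum_{t\in\mathcal C}|t|\,|Z_t-Z_t'|
\leq n-N_{\mathcal C}+2\ell^2\sum_{t\in\mathcal C}|N_t-N_t'|.\]
By Lemma \ref{fringe} and the Cauchy--Schwarz inequality, the last term has mean
at most $4\ell^7(|\mathcal C|+\sqrt{n|\mathcal C|})=o(n/\sqrt\ell)$. Finally,
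Lemma \ref{fringe}, Proposition \ref{itail} and (\ref{tails}) show that
$\EE(n-N_{\mathcal C})\sim c_*n/\sqrt{(1-\varepsilon)\ell}$. The result follows
on letting $\varepsilon\to0$.
\end{proof}

For the converse we must control approximate matches. If $A$ is a set of
vertices of a rooted tree $t$ that does not contain the root, let $t/A$ be the
rooted tree obtained by contracting the edge from each vertex of $A$ to its
parent. We identify the vertex set of $t/A$ with the complement of $A$, and note
that the ancestor relation is inherited from $t$. Say that $t$ and $t'$ are
\emph{$j$-close} if $t/A\cong t'/A'$ for some $A$ and $A'$ with at most $j$
elements each.

\begin{lem}\label{ball}
Let $t'$ be a rooted tree, $j\geq1$ an integer, and $L,Q\geq1$. The number of
shapes $t$ that are $j$-close to $t'$ and satisfy $|t|\leq L$ and
$\sum_{v\in t}d_v^2\leq Q$ is at most
\[(L+j)^j(L^2+1)^{j+\sqrt{jQ}}.\]
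\end{lem}
\begin{proof}
We may assume that $|t'|\leq L+j$, and then there are at most $(L+j)^j$ choices
for $A'$. Fix one, and number the vertices of $u:=t'/A'$ by $1,\dots,|u|$. If
$t/A\cong u$, use the isomorphism to number the vertices of $t$ outside $A$, and
give the numbers $|u|+1,\dots,|t|$ to $A$. A vertex that is neither in $A$ nor a
child of a vertex of $A$ has the same parent in $t$ as in $u$. So $t$ is
determined by the list of the remaining vertices, each paired with its parent.
This list has at most $|A|+\sum_{v\in A}d_v\leq j+\sqrt{jQ}$ entries, and there
are at most $L^2$ possibilities for each entry.
\end{proof}

The idea of the next proof is as follows. A typical rare fringe subtree has
about $\ell$ vertices, of which only about $\ell^{1/2}$ are themselves roots of
rare subtrees. By the previous lemma, keeping its root in a common minor costs
far more than $\ell^{1/2}$ contractions, and so this can seldom be worthwhile.

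\begin{propn}\label{lower}
For every $c'<c_*$, we have $\PP(n-M(T_n,T_n')\geq c'n/\sqrt\ell)\to1$.
\end{propn}
\begin{proof}
Let $\mathcal G$ be the set of shapes $t$ that satisfy
\[I(t)>(1+\varepsilon)\ell,\qquad \ell^{0.99}\leq|t|\leq\ell^{1.01},\qquad
\hgt(t)\leq\ell^{0.51},\qquad\sum_{v\in t}d_v^2\leq\ell^{1.1}.\]
By (\ref{small}), (\ref{tails}), and (\ref{wald}) applied with $G(d)=d^2$, the
probability that $T$ satisfies the first of these conditions but fails one of
the others is $o(\ell^{-1/2})$. Hence
$\nu(\mathcal G)\sim c_*/\sqrt{(1+\varepsilon)\ell}$, by Proposition
\ref{itail}.

Put $j:=\lfloor\ell^{0.6}\rfloor$, and let $\mathcal H$ consist of those shapes
in $\mathcal G$ that are not $j$-close to any fringe subtree of $T_n'$. Lemma
\ref{ball} shows that
$|\mathcal G\setminus\mathcal H|\leq n\exp(C\ell^{0.85}\ln\ell)=n^{1+o(1)}$,
whatever $T_n'$ may be. Every shape in $\mathcal G$ has $\nu$-measure at most
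$n^{-1-\varepsilon}$, and so
$\nu(\mathcal G\setminus\mathcal H)\leq n^{-\varepsilon+o(1)}$. Let $H$ be the
set of vertices $v$ with $T_n(v)\in\mathcal H$. Applying Lemma \ref{fringe}
conditionally on $T_n'$, we find that
\begin{equation}\label{hsize}
\frac{\sqrt\ell}{n}|H|\to\frac{c_*}{\sqrt{1+\varepsilon}}\qquad
\mbox{in probability.}
\end{equation}

Now suppose that $\phi:T_n/A\to T_n'/A'$ is an isomorphism of rooted trees, with
$|A|=|A'|=D$. For $v\notin A$, it restricts to an isomorphism between the
corresponding contractions of $T_n(v)$ and $T_n'(\phi(v))$. Therefore
\[|A\cap T_n(v)|+|A'\cap T_n'(\phi(v))|>j,\qquad\forall v\in H\setminus A.\]
Let $v_1,\dots,v_k$ be the vertices of $H\setminus A$ that have no strict
ancestor in $H\setminus A$. The trees $T_n(v_i)$ are disjoint, and, because
$\phi$ preserves ancestry, so are the trees $T_n'(\phi(v_i))$. Summing the above
inequality gives $kj\leq2D$. Within $T_n(v_i)$, the vertices whose fringe
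subtree has size at least $\ell^{0.99}$ form a rooted tree with at most
$\ell^{0.02}$ leaves and height at most $\ell^{0.51}$. Thus $T_n(v_i)$ contains
at most $2\ell^{0.53}$ vertices of $H$, and
\begin{equation}\label{hd}
|H|\leq D+2k\ell^{0.53}\leq D\left(1+C\ell^{-0.07}\right).
\end{equation}

It remains to allow for the fact that a common minor need not match the roots.
In a largest common minor, the images of the two roots are joined by a path of
length at most $\hgt(T_n)$. Contracting this path produces a rooted isomorphism
as above, with $D\leq n-M(T_n,T_n')+\hgt(T_n)$. Furthermore,
$\hgt(T_n)\leq\ell^2+\#\{v:|T_n(v)|>\ell^2\}$, which has mean $O(n/\ell)$ by
Lemma \ref{fringe} and (\ref{tails}). Combining this with (\ref{hsize}) and
(\ref{hd}), and taking $\varepsilon$ small, completes the proof.
\end{proof}

To deduce Theorem \ref{first}, let $Y_n\geq0$ be the normalised variable in its
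statement. Proposition \ref{lower} implies that $\EE(c_*-Y_n)^+\to0$, and then
Proposition \ref{upper} shows that
$\EE|Y_n-c_*|=\EE Y_n-c_*+2\EE(c_*-Y_n)^+\to0$.

\section{Decomposition of the uniform binary tree}\label{decompsec}

We turn to topological minors, and begin by expressing the problem in terms of
leaves. For binary trees $t$ and $t'$, let $U(t,t')$ be the largest $k$ for
which there are sets $A$ and $A'$ of $k$ leaves such that $t|A$ and $t'|A'$ are
isomorphic as unlabelled, unrooted trees. A largest common topological minor has
no vertex of degree two, since at such a vertex there is an unused edge in both
$t$ and $t'$, which could be added. Moreover, its pendant paths can be prolonged
until they end at leaves of $t$ and $t'$. Hence, for trees with at least two
leaves,
\begin{equation}\label{topu}
\Top(t,t')=2U(t,t')-2.
\end{equation}

From now on we root $B_n$ at a new vertex in the middle of a uniformly chosen
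edge. It is then uniform among the rooted trees with leaves $1,\dots,n$ in which
every internal vertex has two children; $B_1$ is a single leaf. The restriction
$B_n|A$ is rooted at the last common ancestor of $A$, and, for fixed $A$, it is
again uniform. Define $R(t,t')$ in the same way as $U(t,t')$, but with
isomorphisms of rooted trees. We continue to compute $U$, $\Top$ and $\MAST$
with the roots suppressed, so that $R\leq U$. Set
\[R_{a,b}:=R(B_a,B_b'),\qquad r(a,b):=\EE R_{a,b},\qquad
u(a,b):=\EE U(B_a,B_b').\]
Since $R$ and $U$ can only decrease under restriction, their laws are
stochastically increasing in $a$ and $b$.

The self-similarity that we use is a discrete counterpart of that in
\cite{AldRec}, and comes from R\'emy's algorithm, \cite{Remy}. Count an
additional edge above the root, so that $B_m$ has $2m-1$ edges. Then $B_{m+1}$
is obtained from $B_m$ by attaching the leaf $m+1$ to the middle of a uniformly
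chosen edge. Fix $2\leq a\leq n$, and grow $B_n$ from $B_a$ in this way. Each
edge of $B_a$ develops into a region of $B_n$. For $i\leq a$, let $\Lambda_i$ be
the set of leaves in the region that develops from the edge leading to leaf $i$.
This is the leaf set of a fringe subtree of $B_n$, and it contains $i$.

\begin{lem}\label{remy}
(a) There is a vector $(\Delta_1,\dots,\Delta_a)$, independent of $B_a$ and with
$\mathrm{Beta}(\frac12,a-1)$ marginals, such that, given this vector and $B_a$,
the labels $a+1,\dots,n$ are allocated independently, each to $\Lambda_i$ with
probability $\Delta_i$.\\
(b) Given $B_a$ and $\Lambda_1,\dots,\Lambda_a$, the trees $B_n|\Lambda_i$ are
independent and uniform.\\
(c) There is an absolute constant $c_1>0$ such that, if $n=ab$ for an integer
$b$, then $\PP(|\Lambda_i|\geq b\,|\,B_a)\geq c_1$.
\end{lem}
\begin{proof}
Each of the $2a-1$ regions starts with one edge, and gains two edges whenever it
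receives a leaf. The allocation of leaves to regions is thus a P\'olya urn whose
law does not depend on $B_a$, and whose limiting proportions have the
$\mathrm{Dirichlet}(\frac12,\dots,\frac12)$ distribution. This gives (a). Given
the allocation, the regions evolve by independent copies of R\'emy's algorithm,
which gives (b). For (c), on the event $\Delta_i\geq1/a$ the variable
$|\Lambda_i|-1$ dominates a binomial variable with parameters $a(b-1)$ and
$1/a$, whose median is $b-1$. The probability of this event is positive for each
$a$, and it has a positive limit, because $a\Delta_i$ converges in law to a
$\mathrm{Gamma}(\frac12)$ variable.
\end{proof}

Applying this decomposition to both trees allows us to substitute one solution
into another. Put $c_0:=c_1^2$.

\begin{lem}\label{supermult}
Let $a,a'\geq2$ and $b,b'\geq1$. Then $R_{ab,a'b'}$ stochastically dominates a
sum of $K$ independent copies of $R_{b,b'}$, where $K\leq a$ is independent of
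the summands and $\EE K\geq c_0r(a,a')$. In particular,
\begin{equation}\label{sm}
r(ab,a'b')\geq c_0\,r(a,a')\,r(b,b').
\end{equation}
\end{lem}
\begin{proof}
Grow the two trees from $B_a$ and $B_{a'}'$. By a fixed rule, choose an
isomorphism between restrictions of $B_a$ and $B_{a'}'$ that attains $R_{a,a'}$.
It matches $R_{a,a'}$ pairs of leaves $(i,i')$. Keep the pairs for which
$|\Lambda_i|\geq b$ and $|\Lambda_{i'}'|\geq b'$, and let $K$ be their number.
The bound on $\EE K$ follows from Lemma \ref{remy}(c). For each pair that is
kept, restrict the two trees to the $b$ smallest labels of $\Lambda_i$ and the
$b'$ smallest labels of $\Lambda_{i'}'$, and take a largest common rooted
restriction of the results. Substituting these for the corresponding leaves
gives a common rooted restriction of $B_{ab}$ and $B_{a'b'}'$. The required
independence is provided by Lemma \ref{remy}(b).
\end{proof}

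\begin{propn}\label{gamma}
The limit $\gamma:=\lim_{n\to\infty}\ln r(n,n)/\ln n$ exists in $[0,1]$, and
$\ln R_{n,n}/\ln n\to\gamma$ in probability.
\end{propn}
\begin{proof}
By (\ref{sm}) and monotonicity, $r(n,n)\geq(c_0r(a,a))^k$ whenever $a\geq2$ and
$n\geq a^k$. Hence the limit inferior of $\ln r(n,n)/\ln n$ is at least
$\ln(c_0r(a,a))/\ln a$ for every $a$. Since $1\leq r(n,n)\leq n$, this proves the
first claim. Markov's inequality gives the upper bound in the second.

For the lower bound we may suppose that $0<\varepsilon<\gamma$. Fix $a$ such
that $\mu:=c_0r(a,a)\geq a^{\gamma-\varepsilon}>1$. By Lemma \ref{supermult},
$R_{a^k,a^k}$ stochastically dominates a variable $X_k$, where $X_0=1$ and
$X_{k+1}$ is the sum of an independent number $K_k\leq a$ of independent copies
of $X_k$, with $\EE K_k\geq\mu$. Thus $\EE X_k\geq\mu^k$, and
$v_k:=\mathrm{Var}(X_k)/(\EE X_k)^2$ satisfies $v_{k+1}\leq a^2+v_k/\mu$. So
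$(v_k)$ is bounded, and the Paley--Zygmund inequality provides a $p>0$ with
$\PP(X_k\geq\mu^k/2)\geq p$ for all $k$.

To raise this probability to one, fix $m\geq1$ and grow $B_n$ and $B_n'$ from
trees with $2^m$ leaves. Each of these initial trees has height at least $m$,
and so has a restriction that is a rooted caterpillar with $m$ leaves. Match the
two caterpillars. By Lemma \ref{remy}(a), with probability tending to one, all
of the sets $\Lambda_i$ and $\Lambda_i'$ have at least $n/\ell$ elements. On this
event the $m$ matched pairs give independent trials, and, with
$k:=\lfloor\log_a(n/\ell)\rfloor$, we obtain
\[\limsup_{n\to\infty}\PP(R_{n,n}<\mu^k/2)\leq(1-p)^m.\]
As $m$ is arbitrary and $\mu^k\geq n^{\gamma-\varepsilon-o(1)}$, the proof is
complete.
\end{proof}

We still have to remove the roots. This needs an argument, because an unrooted
isomorphism may match a descending path in one tree with an ascending path in
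the other. We correct the orientation by transformations that preserve the law
of the second tree.

\begin{lem}\label{unroot}
For $n\geq2$ and $a,b\leq n$, we have $u(a,b)\leq C\ell\,r(a,b)$.
\end{lem}
\begin{proof}
Write $B=B_a$ and $B'=B_b'$. At each internal vertex of $B'$, call the edge to
the child whose fringe subtree contains the smaller minimal label
\emph{preferred}, and call the fringe subtree at the other child the \emph{side
tree}. The preferred edges divide the vertices into descending paths, each
ending at a leaf. The \emph{generation} of such a path is the number of edges
between it and the root that are not preferred. Let $\theta_iB'$ be the tree
obtained by reversing the order of the side trees along every path of generation
$i$. This leaves the side trees themselves unchanged, and does not alter which
edges are preferred. So $\theta_i$ is an involution, and $(B,\theta_iB')$ has the
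law of $(B,B')$.

We next bound the number of generations. Condition on the unlabelled tree
underlying $B'$, and assign the labels uniformly. Given a leaf, list all $b$
leaves so that the descendants of each of its ancestors form an initial segment.
Every edge above the leaf that is not preferred then produces a new running
minimum among the listed labels. The number $\zeta$ of running minima of a
uniform permutation satisfies $\EE2^\zeta=\prod_{i\leq b}(1+1/i)=b+1$. Hence, with
$m:=\lceil4\log_2n\rceil$, all generations are less than $m$ outside an event of
probability at most $n(n+1)2^{-m}\leq1/n$. We claim that, when they are,
\begin{equation}\label{flip}
U(B,B')\leq(m+2)R(B,B')+\sum_{i=0}^{m-1}R(B,\theta_iB').
\end{equation}
The lemma follows from this on taking expectations.

Let $S$ be a largest common unrooted restriction, which we may assume has at
least three leaves. The roots of its copies in $B$ and $B'$ subdivide edges $e$
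and $e'$ of $S$. If $e=e'$, then $U(B,B')=R(B,B')$. Otherwise, let
$x_1,\dots,x_s$ be the vertices on the path from the middle of $e$ to the middle
of $e'$. Let $S_j$ be the subtree that hangs off this path at $x_j$, and let
$S_0$ and $S_{s+1}$ be the subtrees beyond its two ends. Each $S_j$ is a common
rooted restriction of $B$ and $B'$, and so has at most $R(B,B')$ leaves. The
vertices $x_1,\dots,x_s$ lie in this order on a descending path of $B$, and in
the opposite order on a descending path of $B'$. The latter meets at most one
preferred path of each generation.

Let $J_i$ be the set of $j$ for which $x_j$ lies on the preferred path of
generation $i$, omitting the one that is furthest from the root of $B'$. For
$j\in J_i$, the route from $x_j$ to $x_{j-1}$ starts along a preferred edge, and
so $S_j$ lies in the side tree at $x_j$. In $\theta_iB'$ the trees
$(S_j)_{j\in J_i}$ therefore hang from a descending path in the same order as
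they do in $B$. Together they form a common rooted restriction, and have at most
$R(B,\theta_iB')$ leaves. At most $m+2$ of the indices $0,\dots,s+1$ belong to
none of the sets $J_i$, and this proves (\ref{flip}).
\end{proof}

Proposition \ref{gamma}, Lemma \ref{unroot} and Markov's inequality show that
$u(n,n)=n^{\gamma+o(1)}$, and that $\ln U(B_n,B_n')/\ln n\to\gamma$ in
probability. By (\ref{topu}), this establishes the limit in Theorem
\ref{second}(a) and its version for expectations.

\section{Comparison with agreement subtrees}\label{mastsec}

We now explain the factor of two in Theorem \ref{second}. A label falls into two
given regions, one in each tree, with probability equal to the product of their
relative sizes. With $n$ labels, one can therefore hope to follow a matching
between regions of relative size $n^{-1/2}$. This direction is immediate from
the decomposition.

\begin{propn}\label{mastlower}
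For every $\varepsilon>0$, we have
$\PP(\MAST(B_n,B_n')\geq n^{\gamma/2-\varepsilon})\to1$.
\end{propn}
\begin{proof}
Let $a:=\lfloor\sqrt n/\ell\rfloor$, grow the two trees from $B_a$ and $B_a'$,
and match $R_{a,a}$ pairs of leaves as in the proof of Lemma \ref{supermult}.
Given $B_a$ and $B_a'$, a matched pair $(i,i')$ has
$\Lambda_i\cap\Lambda_{i'}'=\emptyset$ with probability at most
$\EE(1-\Delta_1\Delta_1')^{n-a}$. This tends to zero, because
$a^2\Delta_1\Delta_1'$ converges in law to a strictly positive variable and
$(n-a)/a^2\to\infty$. So, with probability tending to one, at least half of the
intersections are non-empty. One label from each of these gives a set on which
$B_n$ and $B_n'$ agree, and the result follows from Proposition \ref{gamma}.
\end{proof}

In the other direction, an agreement subtree might match regions of very
different sizes, say $1/a$ and $1/b$ with $ab$ close to $n$. This brings no
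advantage, because such a matching can be composed with one in which the two
trees exchange roles. Indeed, $r(a,b)=r(b,a)$, and so (\ref{sm}) gives
\begin{equation}\label{balance}
c_0\,r(a,b)^2\leq r(ab,ab),
\end{equation}
which is also trivially true when $a$ or $b$ is equal to one.

To make use of this, we need to recover regions from an agreement subtree. In
the rest of the section trees are unrooted. A \emph{block} of a binary tree is a
connected set of vertices that is joined to its complement by at most two edges,
and the leaves of a block are the leaves of the tree that it contains.

\begin{lem}\label{blocks}
Let $t$ be a binary tree with $m$ leaves.\\
(a) For each integer $K\geq2$, one can delete edges of $t$ so that at least
$m/(4K)-2$ of the resulting components are blocks with at least $K$ leaves.\\
(b) Suppose that one leaf is chosen from each of a collection of disjoint
blocks, and is labelled by its block. Then the restriction of $t$ to these
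leaves does not depend on the choice.
\end{lem}
\begin{proof}
For (a), root $t$ at a leaf, and repeatedly cut off a minimal fringe subtree of
the remaining tree that contains at least $K$ of the original leaves. Each piece
has fewer than $2K$ leaves, and fewer than $K$ leaves are left over, so the
number $k$ of pieces is at least $(m-K)/(2K)$. The pieces and the remainder, if
there is one, are the vertices of a tree whose edges are those that were cut.
At least half of the vertices of any tree have degree at most two. Hence at
least $k/2-1$ of the pieces are blocks.

For (b), it is enough to change the leaf chosen in one block. Let $s$ be the
subtree spanned by the other chosen leaves. If $s$ does not meet the block, then
all leaves of the block are joined to $s$ at the same point. If it does, then it
crosses the block along a path that contains no branch-point of $s$, and all
leaves of the block are joined to $s$ on this path. In either case the
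restriction is unchanged.
\end{proof}

\begin{propn}\label{mastupper}
For large $n$, we have $\EE\,\MAST(B_n,B_n')\leq C\ell^4\,r(2n,2n)^{1/2}$.
\end{propn}
\begin{proof}
Set $K:=\lceil\ell^2\rceil$. We may generate $B_n'$ by first choosing its
unlabelled shape and then assigning the labels uniformly. A block of $B_n$ with
$x$ leaves and a block of $B_n'$ with $y$ leaves then have at least $K$ labels in
common with probability at most $\binom xK(y/n)^K\leq(xy/n)^K/K!$. There are at
most $Cn^4$ pairs of blocks. So, outside an event of probability at most $1/n$,
every pair of blocks with at least $K$ common labels satisfies $xy>n$. Assume
that this is the case.

Apply Lemma \ref{blocks}(a) to a maximum agreement subtree. Each deleted edge
corresponds to a path in $B_n$ and a path in $B_n'$, and we delete one edge from
each of these paths. This produces at least $\MAST(B_n,B_n')/(4K)-2$ pairs of
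blocks, disjoint within each tree, such that the two blocks of a pair share at
least $K$ labels of the agreement subtree. Take any subcollection of the pairs,
and choose one leaf in each of their blocks. The resulting restrictions of $B_n$
and $B_n'$ are isomorphic: this is clear if we choose shared labels of the
agreement subtree, and by Lemma \ref{blocks}(b) the choice does not matter.

Say that a pair of blocks with $x$ and $y$ leaves has type $i$ if
$2^i\leq n/x<2^{i+1}$, and let $P_i$ be the number of our pairs that have type
$i$, where $0\leq i\leq\log_2n$. Set $P_i:=0$ on the exceptional event. Put
$a_i:=2^i$ and $b_i:=\lceil n/a_i\rceil$. Then $a_i,b_i\leq n$ and
$a_ib_i\leq2n$, and for a pair of type $i$ we have $a_ix>n/2$ and
$b_iy\geq xy>n$. Independently, select $a_i$ leaves of $B_n$ and $b_i$ leaves of
$B_n'$ uniformly without replacement. The restrictions to these leaves have the
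shapes of independent copies of $B_{a_i}$ and $B_{b_i}$. Given $B_n$ and $B_n'$,
both blocks of a pair of type $i$ contain a selected leaf with probability at
least $(1-e^{-1/2})^2\geq1/9$. By the previous paragraph, Lemma \ref{unroot} and
(\ref{balance}),
\[\EE P_i\leq9u(a_i,b_i)\leq C\ell\,r(a_i,b_i)\leq C\ell\,r(2n,2n)^{1/2}.\]
Since $\EE\,\MAST(B_n,B_n')\leq1+4K(2+\sum_i\EE P_i)$, this proves the
proposition.
\end{proof}

By Propositions \ref{gamma}, \ref{mastlower} and \ref{mastupper}, we have
$\EE\,\MAST(B_n,B_n')=n^{\gamma/2+o(1)}$, and Markov's inequality completes the
proof of the limit in Theorem \ref{second}(b). Finally, (\ref{khezeli}) gives
$\gamma\geq0.8928$, and (\ref{bs}) gives $\gamma\leq1-2\varepsilon_0<1$.

\end{document}
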